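\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lem}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Rem}[Theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\spin}{\operatorname{spin}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bE}{\mathbf{E}}

\numberwithin{equation}{section}

\title[Unique continuation for natural elliptic operators]{Unique continuation for natural elliptic operators on Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

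\begin{abstract}
\textit{Natural operators} are the linear differential operators built from the Levi-Civita connection and its curvature by equivariant contractions. Most of them, for instance the Rarita--Schwinger and higher spin Dirac operators, are neither of Laplace nor of Dirac type. Kazdan expected the \textit{unique continuation principle} to hold for the elliptic equations of geometry, and we confirm this for all natural elliptic operators, of any order and on any tensor or spinor bundle. On a connected smooth manifold we prove that: (i) a solution which vanishes to infinite order at one point is zero; (ii) the same holds for every elliptic operator of order $m$ whose coefficients of order $j$ have spin at most $m-j$; (iii) the zero set of a non-trivial solution has codimension at least one, and at least two if $m=1$. The results extend to almost Hermitian, $G_2$- and $\Spin(7)$-structures with arbitrary torsion.
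\end{abstract}

\maketitle

\section{Introduction and results}

\textit{Natural operators} are the linear differential operators which a Riemannian manifold carries by virtue of its metric alone. They are defined as follows. Let $(M^n,g)$, $n\geq2$, have Levi-Civita connection $\nabla$ and curvature tensor $R$. Let $E,F$ be tensor or spinor bundles, that is, bundles associated with finite dimensional unitary representations of $\Spin(n)$. An operator $P$ from sections of $E$ to sections of $F$ is \textit{natural of order} $m\geq1$ if $P\varphi$ is a finite sum of terms
\begin{equation}\label{natural}
c\,\big(\nabla^{i_1}R\otimes\cdots\otimes\nabla^{i_p}R\otimes\nabla^j\varphi\big)\,,\qquad (i_1+2)+\dots+(i_p+2)+j\leq m\,,
\end{equation}
where $p\geq0$ and $c$ is a constant equivariant linear map. Equality in \eqref{natural} expresses homogeneity under constant rescalings of $g$ (see \cite{ABP,Stredder} for background), and the inequality also admits eigenvalue equations. We call $P$ \textit{elliptic} if its symbol of order $m$ is injective at every real covector $\xi\neq0$. Thus overdetermined systems are included.

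The best known examples are the Hodge Laplacian, the Lichnerowicz Laplacian and the Dirac operator. In these cases $P$ or $P^2$ has the scalar symbol $\pm|\xi|^2$. By Aronszajn's theorem \cite{Aronszajn} they have the \textit{strong unique continuation property}: a solution of $P\varphi=0$ which vanishes to infinite order at a point of a connected manifold is identically zero.

In general the symbol of a natural operator is far from scalar. Let $S$ be the spinor bundle, and let $S_{3/2}\subset T^*M\otimes S$ be the kernel of Clifford multiplication. The \textit{Rarita--Schwinger operator} is
\begin{equation}\label{RS}
\mathcal{Q}=\operatorname{pr}_{S_{3/2}}\circ\, D|_{S_{3/2}}\,,
\end{equation}
where $D$ is the twisted Dirac operator on $T^*M\otimes S$. It is elliptic for $n\geq3$, but it is not of Dirac type (see \cite{BaerMazzeo,HommaSemmelmann}). Further examples are its higher spin analogues, the elliptic Stein--Weiss operators classified by Branson \cite{Branson}, and the conformally invariant operators on forms of Branson and Gover \cite{BransonGover}.

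Ellipticity alone does not imply unique continuation. One of the counterexamples of Pli\'s \cite{Plis} has smooth coefficients and principal part $(\partial_t-i\partial_x)^6$, so that even a rotation equivariant symbol is not enough. On the other hand, Kazdan \cite{Kazdan} expressed the expectation that such failures do not occur for equations of geometric origin. For linear equations this leads to the following question.

\smallskip
\textit{Does every natural elliptic operator on a smooth Riemannian manifold have the unique continuation property?}
\smallskip

If $g$ is real analytic, then so are the solutions, and the answer is immediate. For smooth data the results known to us concern special classes. Overdetermined systems of finite type can be prolonged to a connection \cite{BCEG}. The Lam\'e system was treated in \cite{DehmanRobbiano,AITY,AlessandriniMorassi}, and second order systems satisfying additional technical conditions in \cite{HLNS}. For the principal part $\Delta^k$, the theorem of Protter \cite{Protter} and its refinements \cite{LeBorgne,ColombiniKoch} allow lower order terms of order at most $3k/2$, whereas curvature terms have order $2k-2$. Unique continuation for natural operators of higher order appears as a hypothesis in \cite{CaseLinYuan,HPP}.

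Throughout the paper manifolds are \textit{connected} and all data are \textit{smooth}. Our main result answers the question.

\begin{Theorem}\label{thm-natural}
Let $P$ be a natural elliptic operator on $(M,g)$, of any order and between any tensor or spinor bundles. If $P\varphi=0$ and $\varphi$ vanishes to infinite order at one point, then $\varphi\equiv0$.
\end{Theorem}

The proof uses only one property of the coefficients. Let $H\in i\,\mathfrak{so}(n)$ be the generator of rotations in a fixed plane, normalized so that its non-zero eigenvalues on $V=\C^n$ are $\pm1$. For a representation $\bE$, let $\bE_{\leq s}$ be the sum of all subrepresentations on which the eigenvalues of $H$ have modulus at most $s$. We say that $v\in\bE$ has \textit{spin at most} $s$, and write $\spin(v)\leq s$, if $v\in\bE_{\leq s}$. For $s<0$ this means $v=0$. The same terminology applies to sections of the associated bundle. From now on we also allow $E$ and $F$ to be twisted by Hermitian bundles with connection, on whose fibres $\Spin(n)$ acts trivially.

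\begin{Theorem}\label{thm-spin}
Let
\begin{equation}\label{P}
P=\sum_{j=0}^m a_j\nabla^j\,,\qquad a_j\in C^\infty\big(\Hom((T^*M)^{\otimes j}\otimes E,F)\big)\,,
\end{equation}
be elliptic, and assume that $\spin(a_j)\leq m-j$ for all $j$. Then $P$ has the strong unique continuation property.
\end{Theorem}

As a geometric application we obtain uniqueness in the Cauchy problem and a bound on zero sets. The deduction of the second from strong unique continuation goes back to B\"ar \cite{Baer}.

\begin{Theorem}\label{thm-zero}
Let $P$ be as in Theorem \ref{thm-natural} or \ref{thm-spin}, and let $\varphi\not\equiv0$ solve $P\varphi=0$. Then the derivatives of $\varphi$ of order less than $m$ cannot all vanish along a piece of hypersurface. The zero set of $\varphi$ is contained in a countable union of smooth submanifolds of codimension one, and of codimension two if $m=1$.
\end{Theorem}

Our method comes from the work of Branding, Montaldo, Oniciuc and Ratto on polyharmonic maps \cite{BMOR} (see also \cite{BrandingOniciuc}). They adjoin iterated Laplacians of the tension field and their first derivatives as new variables, until the enlarged unknown satisfies Aronszajn's second order inequality. For a non-scalar symbol it is not evident which variables to adjoin, or that finitely many will do. We take all components of the derivatives of $\varphi$ for which
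\[
\textit{order of the derivative}\ +\ \textit{spin of the component}\ \leq\ N\,.
\]
Curvature terms respect this bound, and Hilbert's basis theorem shows that the system closes when $N$ is large.

In Section \ref{sec-G} we replace Aronszajn's inequality by one of fourth order. This relaxes the hypothesis of Theorem \ref{thm-spin} to $\spin(a_j)\leq3(m-j)$, which is enough to cover other geometric structures, with torsion, and semilinear Rarita--Schwinger equations. Apart from these equations we treat only linear problems, and we do not claim that the spin bounds are optimal.

We use the following conventions. The Laplace--Beltrami operator is $\Delta=\dive\nabla$. Symbols are computed by replacing $\nabla$ with $\xi$, so that $\Delta$ has symbol $|\xi|^2$. Real bundles are complexified. The arguments are local, so no global spin structure is needed for tensor bundles. We work on a coordinate ball $U$ with an oriented orthonormal frame $e_1,\dots,e_n$, which identifies $E|_U$ with $U\times\bE$. The letter $C$ stands for positive constants.

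\section{Proof of the main results}\label{sec-proof}

The only analytic input of this section is Aronszajn's theorem, in its strong form and for systems (see \cite[p.~248]{Aronszajn}).

\begin{Theorem}\label{thm-aro}
Let $\Delta$ be the Laplacian of a smooth metric on a connected open set $D\subset\R^n$. Let $u=(u^1,\dots,u^q)$ be a smooth function on $D$ such that
\begin{equation}\label{aro}
|\Delta u|\leq C\big(|u|+|\nabla u|\big)\,.
\end{equation}
If $u$ vanishes to infinite order at a point of $D$, then $u\equiv0$.
\end{Theorem}

We shall use three elementary facts about spin. Here $\cH_j$ is the space of harmonic homogeneous polynomials of degree $j$ in $\xi\in\R^n$.
\begin{enumerate}
\item[(S1)] Equivariant linear maps do not increase spin, and $\spin(v\otimes v')\leq\spin(v)+\spin(v')$. If $\bE=\bE_{\leq s}$, then the same holds for the dual $\bE^*$.
\item[(S2)] The elements of spin $0$ are exactly those fixed by $\Spin(n)$. This group acts transitively on the unit sphere of $\R^n$.
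\item[(S3)] The elements of $V$ have spin at most $1$, and every non-zero element of $\cH_j$ has spin exactly $j$.
\end{enumerate}
Property (S1) follows from the definition, and (S2) holds because the conjugates of $H$ span $i\,\mathfrak{so}(n)$. For (S3), note that $(\xi_1\pm i\xi_2)^j\in\cH_j$ are eigenvectors of $H$ with the extreme eigenvalues. They span $\cH_j$ if $n=2$, and $\cH_j$ is irreducible if $n\geq3$.

The subbundles defined by $\bE_{\leq s}$ are parallel. Hence, for every section $a$,
\begin{equation}\label{spin-nabla}
\spin(a)\leq s\quad\Longrightarrow\quad\spin(\nabla^i a)\leq s+i\,.
\end{equation}
Since $1$ is a simple eigenvalue of $H$ on $V$, two-forms have spin at most $1$. As $R$ is a section of $\Lambda^2\otimes\Lambda^2$, we obtain
\begin{equation}\label{spin-R}
\spin(\nabla^iR)\leq i+2\,.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm-spin}]
We begin with an example in which the new variables can be written down at once.

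\textbf{A special case.} Let $\varphi$ be a one-form with $\Delta\varphi+\alpha\nabla\dive\varphi=0$, where $\alpha\neq-1$ is constant and $\Delta$ is the connection Laplacian. Taking the divergence gives
\[
(1+\alpha)\Delta\dive\varphi=-\dive(\operatorname{Ric}\varphi)\,.
\]
So the components of $u=(\varphi,\dive\varphi)$ satisfy \eqref{aro}. This is the classical reduction of the Lam\'e system, compare \cite{AITY}. For symmetric tensors of higher rank one has to take the divergence many times. This produces curvature terms with many derivatives of $\varphi$, and the point of the general argument is to keep track of them.

\textbf{The general case.} Fix an integer $\kappa\geq1$. Only $\kappa=1$ is needed here, while $\kappa=3$ will be used in Section \ref{sec-G}. For an integer $N$, let $\cD_N(E,F)$ be the space of differential operators on $U$ which can be written as finite sums
\begin{equation}\label{def-D}
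A=\sum_j a_j\nabla^j\,,\qquad \spin(a_j)\leq N-\kappa j\,.
\end{equation}
It is a module over $C^\infty(U)$. For $\kappa=1$ the hypothesis of the theorem says that $P\in\cD_m(E,F)$. For the trivial line bundle, which we denote by $\C$, we have
\begin{equation}\label{basic}
e_i\in\cD_{\kappa+1}(\C,\C)\,,\qquad\Delta\in\cD_{2\kappa}(\C,\C)\,.
\end{equation}

\begin{Lem}\label{lem-calculus}
{\rm (i)} If $A\in\cD_N(E,F)$ and $B\in\cD_{N'}(F,F')$, then $BA\in\cD_{N+N'}(E,F')$.

{\rm (ii)} Every $A\in\cD_N(E,F)$ has a representation \eqref{def-D} in which each $a_j$ is symmetric in its $j$ derivative slots. In particular, if $A$ has order at most $d$, then its symbol of order $d$ has spin at most $N-\kappa d$.
\end{Lem}

\begin{proof}
By the Leibniz rule, $b\nabla^i\circ a\nabla^j$ is a sum of terms $a'\nabla^{i+j-l}$, $0\leq l\leq i$, where $a'$ is the image of $b\otimes\nabla^la$ under an equivariant map. By (S1) and \eqref{spin-nabla},
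\[
\spin(a')\leq(N'-\kappa i)+(N-\kappa j)+l\leq N+N'-\kappa(i+j-l)\,.
\]
This proves (i).

By the Ricci identity, interchanging two adjacent slots of $\nabla^j$ changes it by an operator $\nabla^{j-2-l}\circ\mathcal R\circ\nabla^{l}$, where $\mathcal R$ is the curvature of $(T^*M)^{\otimes l}\otimes E$. Now $\mathcal R$ is the sum of an equivariant image of $R$ and of the curvature of the twisting bundle. So $\spin(\mathcal R)\leq2\leq2\kappa$. By the proof of (i), the change lies in $\cD_{\kappa j}$ and involves fewer than $j$ derivatives. We may therefore symmetrize the coefficients in \eqref{def-D} one after the other, starting from the top, without leaving $\cD_N$. Once all coefficients are symmetric, the highest non-zero one is the principal symbol.
\end{proof}

Next we pass to an equation with scalar principal part. For higher spin Dirac operators on flat space, explicit factorizations of this kind were found by Eelbode and \v Sm\'id \cite{EelbodeSmid}.

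\begin{Lem}\label{lem-L}
Let $P\in\cD_{\kappa m}(E,F)$ be elliptic of order $m$. Then there are an integer $k\geq1$ and a differential operator $Q$ such that $L=QP$ belongs to $\cD_{2\kappa k}(E,E)$ and has principal symbol $|\xi|^{2k}\operatorname{Id}$.
\end{Lem}

\begin{proof}
The principal symbol $p(x,\xi)$ of $P$ has spin $0$, so it is equivariant by (S2). For real $\xi$, put $h=p^*p$. This is an equivariant matrix polynomial of degree $2m$, positive definite for $\xi\neq0$. Its determinant is constant on the unit sphere. Hence $\det h=\gamma(x)|\xi|^{2k}$, where $k=m\operatorname{rank}E$ and $\gamma$ is smooth and positive.

Let $\operatorname{adj}h$ be the adjugate matrix. The polynomial $q=\gamma^{-1}(\operatorname{adj}h)\,p^*$ is equivariant of degree $2k-m$, and $qp=|\xi|^{2k}\operatorname{Id}$. Thus $Q=q\nabla^{2k-m}$ lies in $\cD_{\kappa(2k-m)}(F,E)$, and we conclude by Lemma \ref{lem-calculus}.
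\end{proof}

We now choose the new variables. Let $\cP=\C[\xi_1,\dots,\xi_n]\otimes\bE^*$ be the space of symbols of scalar valued operators on $E$, and let $\cP^d$ be its homogeneous part of degree $d$. For $\mu\in\cP^d$, let $\Op(\mu)=\mu\nabla^d$, where $\mu$ is regarded as a symmetric coefficient with constant components in our frame. We extend $\Op$ to $\cP$ by linearity, and we set
\begin{equation}\label{def-M}
\cM_N=\bigoplus_{d\geq0}(\cP^d)_{\leq N-\kappa d}\,.
\end{equation}
This space is finite dimensional, since only degrees $d\leq N/\kappa$ contribute. Moreover, $\Op(\cM_N)\subset\cD_N(E,\C)$, and by (S1)--(S3)
\begin{equation}\label{mult}
\cM_N\subset\cM_{N+1}\,,\qquad \xi_i\,\cM_N\subset\cM_{N+\kappa+1}\,,\qquad|\xi|^2\cM_N\subset\cM_{N+2\kappa}\,.
\end{equation}
We fix an integer $b$ such that $\bE=\bE_{\leq b}$.

The next lemma is the reason why finitely many variables suffice. Its proof uses the Rees module of a filtration, as in the standard theory of good filtrations.

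\begin{Lem}\label{lem-algebra}
Let $k,c\geq1$ be integers and write $N'=N+c(\kappa+1)$. For all sufficiently large $N$,
\begin{equation}\label{generation}
\cM_{N'}\subset\cM_N+\sum_{|\alpha|=c}\xi^\alpha\cM_N+|\xi|^{2k}\cM_{N'-2\kappa k}\,.
\end{equation}
\end{Lem}

\begin{proof}
Let $t$ be an indeterminate. The polynomial ring $\mathcal A=\C[X_1,\dots,X_n,Y,T]$ acts on $\cP[t]$ by multiplication through
\[
X_i=\xi_i\,t^{\kappa+1}\,,\qquad Y=|\xi|^2\,t^{2\kappa}\,,\qquad T=t\,.
\]
We grade everything by powers of $t$. By \eqref{mult}, $\widetilde\cM=\bigoplus_{N\geq0}\cM_Nt^N$ is a graded $\mathcal A$-module. We claim that
\begin{equation}\label{inclusion}
t^b\,\widetilde\cM\subset\mathcal A\cdot\bE^*\,.
\end{equation}

Indeed, there is an equivariant decomposition
\[
\cP^d=\bigoplus_{2a+j=d}|\xi|^{2a}\,\cH_j\otimes\bE^*\,.
\]
Let $\mu\in\cP^d$ have spin at most $N-\kappa d$, and let $|\xi|^{2a}\eta$, $\eta\in\cH_j\otimes\bE^*$, be one of its non-zero components. Then $\spin(\eta)\leq N-\kappa d$. Choose $v\in\bE$ with $\eta(v)\neq0$. By (S1), the element $\eta(v)\in\cH_j$ has spin at most $N-\kappa d+b$. So (S3) gives $j\leq N-\kappa d+b$, that is,
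\[
2\kappa a+(\kappa+1)j\leq N+b\,.
\]
Therefore $|\xi|^{2a}\eta\,t^{N+b}$ is obtained from $\bE^*$ by applying $Y^a$, polynomials of degree $j$ in $X$, and a non-negative power of $T$. This proves \eqref{inclusion}.

The module $\mathcal A\cdot\bE^*$ is finitely generated and $\mathcal A$ is Noetherian. By \eqref{inclusion}, $\widetilde\cM$ is finitely generated too. Choose homogeneous generators, of degree at most $N_0$, say. Every element of $\cM_{N'}t^{N'}$ is then a linear combination of terms $X^\alpha Y^aT^l\omega$ of degree $N'$, where $\omega$ is a generator. For such a term,
\[
(\kappa+1)|\alpha|+2\kappa a+l\geq N'-N_0\,.
\]
If $N$ is large, this forces $l\geq c(\kappa+1)$, or $|\alpha|\geq c$, or $a\geq k$. In these three cases the term belongs to the first, the second or the third summand of \eqref{generation}, respectively.
\end{proof}

Fix $N\geq b$ for which \eqref{generation} holds, with $k$ as in Lemma \ref{lem-L}. Let $\mu_1,\dots,\mu_q$ be a basis of $\cM_N$. For a section $\varphi$ of $E$ we define the vector-valued function
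\begin{equation}\label{def-u}
u=\begin{pmatrix}\Op(\mu_1)\varphi\\ \vdots\\ \Op(\mu_q)\varphi\end{pmatrix}.
\end{equation}
Since $\bE^*\subset\cM_N$, the components of $\varphi$ are linear combinations of those of $u$.

\begin{Lem}\label{lem-closure}
Assume that $L\varphi=0$, and let $A\in\cD_{N'}(E,\C)$. Then $A\varphi$ is a linear combination, with smooth coefficients, of the components of $u$ and of their derivatives of order at most $c$.
\end{Lem}

\begin{proof}
We use induction on the order $d$ of $A$, starting from $A=0$. By Lemma \ref{lem-calculus}\,(ii), the principal symbol of $A$ is a finite sum $\sum_\nu f_\nu(x)\,\nu$, where $f_\nu\in C^\infty(U)$ and $\nu\in\cM_{N'}\cap\cP^d$. All the spaces in \eqref{generation} are graded by the degree in $\xi$. Hence
\[
\nu=\mu+\sum_{|\alpha|=c}\xi^\alpha\mu_\alpha+|\xi|^{2k}\mu'\,,
\]
where $\mu,\mu_\alpha\in\cM_N$ and $\mu'\in\cM_{N'-2\kappa k}$ are homogeneous of degrees $d$, $d-c$ and $d-2k$. Put
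\[
B_\nu=\Op(\mu)+\sum_{|\alpha|=c}e_1^{\alpha_1}\cdots e_n^{\alpha_n}\Op(\mu_\alpha)+\Op(\mu')L\,.
\]
By \eqref{basic} and Lemmas \ref{lem-calculus} and \ref{lem-L}, the operator $B_\nu$ belongs to $\cD_{N'}(E,\C)$ and has principal symbol $\nu$. Since $L\varphi=0$, the function $B_\nu\varphi$ has the required form. The operator $A-\sum_\nu f_\nu B_\nu$ belongs to $\cD_{N'}(E,\C)$ and has order less than $d$, so the induction hypothesis applies to it.
\end{proof}

We can now finish the proof. Take $\kappa=c=1$, so that $N'=N+2$. Let $P\varphi=0$, and let $\varphi$ vanish to infinite order at a point $x_0\in U$. Then $L\varphi=0$, and $u$ vanishes to infinite order at $x_0$. By \eqref{basic} and Lemma \ref{lem-calculus}\,(i), each operator $\Delta\circ\Op(\mu_a)$ belongs to $\cD_{N+2}(E,\C)$. So Lemma \ref{lem-closure} shows that $u$ satisfies \eqref{aro} on a smaller ball around $x_0$. By Theorem \ref{thm-aro}, $u$ vanishes on this ball, and so does $\varphi$.

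Thus the set of points where $\varphi$ vanishes to infinite order is open. It is also closed, and $M$ is connected.
\end{proof}

\begin{Rem}
Let $\kappa=1$. For one-forms, $n\geq3$ and $N=1$, the variables \eqref{def-u} are $\varphi$ and $\dive\varphi$, as in the special case above. For functions they are, up to lower order terms, the trace-free symmetric parts of $\nabla^j\Delta^a\varphi$ with $2(a+j)\leq N$. This list is the counterpart of the one in \cite{BMOR}.
\end{Rem}

\begin{proof}[Proof of Theorem \ref{thm-natural}]
By (S1) and \eqref{spin-R}, the coefficient of $\nabla^j\varphi$ in the term \eqref{natural} has spin at most $(i_1+2)+\dots+(i_p+2)\leq m-j$. Hence Theorem \ref{thm-spin} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-zero}]
By Theorem \ref{thm-spin}, every zero of $\varphi$ has finite order.

Suppose that the derivatives of order less than $m$ vanish on the hypersurface $\{x^n=0\}$ of some chart. Since $p(x,dx^n)$ is injective, the equation expresses $\partial_n^m\varphi$ through derivatives of $\varphi$ which contain $\partial_n$ fewer than $m$ times. Differentiating this relation repeatedly, we find that $\varphi$ vanishes to infinite order on the hypersurface. This is a contradiction.

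Now let $Z_j$ be the set of zeros of order exactly $j\geq1$. Choose coordinates centred at a point of $Z_j$. The real and imaginary parts of the derivatives of order $j-1$ of the components of $\varphi$ vanish on $Z_j$. At least one of these functions has non-zero differential at the origin. So $Z_j$ is locally contained in a hypersurface.

Finally, let $m=1$, and suppose that all these differentials at the origin are multiples of a single real covector $\xi\neq0$. Then the leading Taylor term of $\varphi$ is $(\xi\cdot x)^jv$ with $v\neq0$. The term of degree $j-1$ in $P\varphi=0$ gives $p(0,\xi)v=0$, contrary to ellipticity. Hence two of the differentials are independent, and $Z_j$ is locally contained in a submanifold of codimension two. We conclude by covering each $Z_j$ with countably many charts.
\end{proof}

\begin{Rem}
The theorems above apply to the following operators, with no assumption on the curvature.
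\begin{itemize}
\item[(a)] The Rarita--Schwinger operator \eqref{RS}, the higher spin Dirac operators and all elliptic Stein--Weiss operators \cite{Branson}, possibly twisted by a connection. In particular, for $n\geq3$ the zero set of an eigensection of $\mathcal Q$ has Hausdorff dimension at most $n-2$.
\item[(b)] Every natural conformally invariant operator which is elliptic, for example the elliptic ones among the operators on forms constructed in \cite{BransonGover}.
\item[(c)] Every elliptic system of order $m$ on a domain of $\R^n$ which is a sum of terms $D_1(fD_2\varphi)$. Here $f$ is a smooth function, and $D_1,D_2$ are rotation equivariant operators with constant coefficients whose orders add up to at most $m$. Such a system lies in $\cD_m$, $\kappa=1$, by Lemma \ref{lem-calculus}. This covers the isotropic strain gradient and microstructure models of Mindlin \cite{Mindlin} with smooth variable moduli, whenever they are elliptic.
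\end{itemize}
\end{Rem}

\section{Unique continuation theorems for $G$-structures}\label{sec-G}

In this section $G$ is one of the groups
\[
\Spin(n)\,,\qquad \mathrm U(l)\,,\ \mathrm{SU}(l)\quad(n=2l\geq4)\,,\qquad G_2\quad(n=7)\,,\qquad\Spin(7)\quad(n=8)\,,
\]
acting on $\R^n$ in the usual way. We assume that $M$ carries a $G$-structure and that $\nabla$ is any $G$-connection, with torsion $\Theta$ and curvature $R$. No integrability condition is imposed. The bundles $E,F$ are now associated with representations of $G$, and may be twisted as before.

Natural operators are defined as in \eqref{natural}, with two changes: the maps $c$ are only $G$-equivariant, and we allow factors $\nabla^i\Theta$, each of which contributes $i+1$ to the inequality. The Levi-Civita connection differs from $\nabla$ by a term linear in $\Theta$, so operators built from it and from the structure tensors are included.

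Spin is defined by means of the following element $H\in i\,\mathfrak g$. For $\Spin(n)$ we keep the previous choice. For $\mathrm U(l)$ and $\mathrm{SU}(l)$ we take $H=\operatorname{diag}(1,0,\dots,0,-1)$. For $G_2$ and for $\Spin(7)$ acting on $\R^8$ we take any $H$ whose largest eigenvalue on $V$ is $1$.

\begin{Theorem}\label{thm-G}
Let $P$ be an elliptic operator of the form \eqref{P} such that $\spin(a_j)\leq3(m-j)$ for all $j$. Then $P$ has the strong unique continuation property, and the conclusions of Theorem \ref{thm-zero} hold. This applies in particular to every natural elliptic operator of the $G$-structure.
\end{Theorem}

\begin{Theorem}\label{thm-RS}
Let $M$ be a Riemannian spin manifold of dimension $n\geq3$, and let $f\colon S_{3/2}\to S_{3/2}$ be any smooth fibre preserving map. If two solutions of $\mathcal Q\psi=f(\psi)$ agree to infinite order at one point, then they coincide.
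\end{Theorem}

The torsion can have spin $3$, and this is why we need $\kappa=3$. With this choice $\Delta^2$ has the same weight as three vector fields, and the variables \eqref{def-u} will satisfy an inequality of fourth order. For a scalar unknown, strong unique continuation for such inequalities is due to Le Borgne \cite{LeBorgne}. We derive the version for systems from the following Carleman estimate of Escauriaza and Vessella \cite{EscauriazaVessella} (see also \cite{NRT}).

\begin{Theorem}\label{thm-carleman}
Let $(a^{ij})$ be a real symmetric matrix on the unit ball of $\R^n$, with $a^{ij}(0)=\delta^{ij}$, whose ellipticity and Lipschitz constants are bounded by $\Lambda$. There are constants $C,\tau_0,\rho>0$ and an increasing radial function $w$, all depending only on $n$ and $\Lambda$, such that $|x|/C\leq w\leq|x|$, $|\nabla w|\leq C$ and
\[
\tau^{3}\int w^{-1-2\tau}|v|^2+\tau\int w^{1-2\tau}|\nabla v|^2\leq C\int w^{2-2\tau}\big|\partial_i(a^{ij}\partial_jv)\big|^2
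\]
for all $\tau\geq\tau_0$ and $v\in C_c^\infty(B_\rho\setminus\{0\})$.
\end{Theorem}

\begin{Lem}\label{lem-fourth}
Let $u=(u^1,\dots,u^q)$ be smooth near $x_0$, vanish to infinite order at $x_0$, and satisfy
\begin{equation}\label{fourth}
|\Delta^2u|\leq C\sum_{|\alpha|\leq3}|\partial^\alpha u|\,.
\end{equation}
Then $u=0$ in a neighbourhood of $x_0$.
\end{Lem}

\begin{proof}
Choose coordinates with $x_0=0$ and $g_{ij}(0)=\delta_{ij}$. For small $\delta>0$, replace $g_{ij}(x)$ by $g_{ij}(\delta x)$ and $u(x)$ by $u(\delta x)$. On the unit ball the new metrics and their derivatives are bounded uniformly in $\delta$, and \eqref{fourth} holds with $C\delta$ in place of $C$. Below, $C$ is independent of $\delta$ and $\tau$, and $\|\cdot\|$ is the $L^2$ norm. Put
\[
I_\tau(v)=\tau^{3/2}\|w^{-1/2-\tau}v\|+\tau^{1/2}\|w^{1/2-\tau}\nabla v\|+\tau^{-1/2}\|w^{3/2-\tau}\nabla^2v\|\,.
\]
We claim that, for large $\tau$,
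\begin{equation}\label{carleman}
I_\tau(v)\leq C\|w^{1-\tau}\Delta v\|\,.
\end{equation}
For the first two terms this is Theorem \ref{thm-carleman}, since the first order difference between $\Delta$ and $\partial_i(g^{ij}\partial_j)$ is absorbed. On each ball $B(x,2|x|/\tau)$ the weight $w^{-\tau}$ varies by a bounded factor. Summing the interior $H^2$ estimates over a cover by such balls with bounded overlap, we get
\[
\|w^{3/2-\tau}\nabla^2v\|\leq C\|w^{3/2-\tau}\Delta v\|+C\tau^2\|w^{-1/2-\tau}v\|\,.
\]
This proves \eqref{carleman}. By cutting off near the origin, it extends to all $v\in C_c^\infty(B_\rho)$ which vanish to infinite order at $0$.

We introduce the new variables $v_0=(u,\partial_1u,\dots,\partial_nu)$ and $v_1=\Delta u$. They satisfy
\begin{align*}
|\Delta v_0|&\leq C\big(|v_1|+|\nabla v_1|+|v_0|+|\nabla v_0|\big)\,,\\
|\Delta v_1|&\leq C\delta\big(|v_0|+|\nabla v_0|+|\nabla^2v_0|\big)\,.
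\end{align*}
Let $\chi\in C_c^\infty(B_\rho)$ be equal to $1$ on $B_{\rho/2}$, and let $w_0$ be the value of $w$ on $\partial B_{\rho/2}$. The functions $\chi v_0$ and $\chi v_1$ satisfy the same inequalities, up to bounded errors supported where $w\geq w_0$. We apply \eqref{carleman} to $\chi v_0$ with parameter $\tau+\frac12$, and to $\chi v_1$ with parameter $\tau$. Since $w\leq1$, we find
\begin{align*}
I_{\tau+1/2}(\chi v_0)&\leq C\tau^{-1/2}\big(I_\tau(\chi v_1)+I_{\tau+1/2}(\chi v_0)\big)+C'w_0^{-\tau}\,,\\
I_\tau(\chi v_1)&\leq C\delta\,\tau^{1/2}I_{\tau+1/2}(\chi v_0)+C'w_0^{-\tau}\,,
\end{align*}
where $C'$ does not depend on $\tau$. Fix $\delta$ small and insert the second inequality into the first. For large $\tau$ we obtain $I_{\tau+1/2}(\chi v_0)\leq CC'w_0^{-\tau}$. Letting $\tau\to\infty$, we conclude that $u=0$ where $w<w_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-G} and Theorem \ref{thm-RS}]
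We work in a local $G$-frame and take $\kappa=3$. First we check the facts on which Lemmas \ref{lem-calculus}--\ref{lem-closure} rest.

Property (S1) and the implication \eqref{spin-nabla} are unchanged. Property (S2) holds with $\Spin(n)$ replaced by the normal subgroup of $G$ whose Lie algebra is spanned by the conjugates of $iH$. This subgroup is $\mathrm{SU}(l)$ if $G=\mathrm U(l)$, and $G$ otherwise. In all cases it is transitive on the unit sphere.

In (S3), the bound for $V$ holds by our choice of $H$. Under $\mathrm U(l)$ and $\mathrm{SU}(l)$, the space $\cH_j$ is the sum of the irreducible spaces of harmonic polynomials of bidegree $(p,p')$, $p+p'=j$. Each of these contains $z_1^p\bar z_l^{\,p'}$, on which $H$ has an eigenvalue of modulus $j$. For $G_2$ and $\Spin(7)$, the stabilizer of a unit vector is transitive on the orthogonal unit sphere. So $\cH_j$ contains only one zonal function up to scale, and is therefore irreducible. If $H\zeta=\zeta$, $0\neq\zeta\in V$, then $\zeta\cdot\zeta=0$, and $(\zeta\cdot\xi)^j\in\cH_j$ has an eigenvalue of modulus $j$. Thus (S3) holds in every case.

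A tensor of rank $r$ has spin at most $r$. Hence, instead of \eqref{spin-R}, we have
\begin{equation}\label{spin-G}
\spin(\nabla^i\Theta)\leq i+3\leq3(i+1)\,,\qquad\spin(\nabla^iR)\leq i+4\leq3(i+2)\,.
\end{equation}
The Ricci identity now has two terms: a curvature term, and a contraction of $\Theta$ with one covariant derivative. By \eqref{spin-G} both lie in $\cD_6=\cD_{2\kappa}$, and both have order less than two. This is all that the proof of Lemma \ref{lem-calculus} requires. Finally, $\Delta$ differs from the trace of $\nabla^2$ by a vector field, which lies in $\cD_4$. So \eqref{basic} remains true. Therefore Lemmas \ref{lem-calculus}--\ref{lem-closure} hold in the present setting.

The hypothesis of Theorem \ref{thm-G} says that $P\in\cD_{3m}(E,F)$. We take $c=3$, so that $N'=N+12$, and we define $u$ by \eqref{def-u}. Each operator $\Delta^2\circ\Op(\mu_a)$ belongs to $\cD_{N+12}(E,\C)$. If $P\varphi=0$, then Lemma \ref{lem-closure} shows that $u$ satisfies \eqref{fourth} locally. By Lemma \ref{lem-fourth}, the set where $\varphi$ vanishes to infinite order is open, and strong unique continuation follows as before. The proof of Theorem \ref{thm-zero} used only this property and ellipticity. Natural operators satisfy the hypothesis by \eqref{spin-G}. This proves Theorem \ref{thm-G}.

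Now let $\psi,\tilde\psi$ be as in Theorem \ref{thm-RS}. Their difference solves $(\mathcal Q-A)(\psi-\tilde\psi)=0$, where
\[
A=\int_0^1 d^{\mathrm{fibre}}f\big(\tilde\psi+s(\psi-\tilde\psi)\big)\,ds
\]
is a smooth real linear endomorphism of $S_{3/2}$. Let $E$ be the complexification of the real bundle underlying $S_{3/2}$. Its elements have spin at most $3/2$, so $\spin(A)\leq3$ by (S1). Hence $\mathcal Q-A$ satisfies the hypothesis of Theorem \ref{thm-G} with $m=1$, and $\psi=\tilde\psi$.
\end{proof}

\end{document}
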